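\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Eigenvalue gaps and Anosov representations over the primitive subflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when Anosov representations over the primitive subflow of the free group $F_n$ are characterized by a uniform eigenvalue gap on primitive elements. For representations into $\GL(d,\R)$, this is the case exactly when $d=2$ or $(n,d)=(2,3)$. For actions on Gromov hyperbolic spaces, we prove that primitive-displacing implies primitive-stable for all $n\geqslant3$. It follows that Minsky's domain of discontinuity in the $\PSL(2,\mathbb C)$-character variety cannot be extended across any of its boundary points.
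\end{abstract}

\maketitle

\section{Introduction}

Anosov representations of a hyperbolic group $\Gamma$ are defined by a domination property along its geodesic flow. Wang \cite{Wang} studied the representations that have this property only over the subflow $S_P$ determined by a closed, $\Gamma$-invariant set $P\subset\partial^{(2)}\Gamma$. Let $\Gamma_P^+$ be the set of elements on the forward half of a geodesic that passes through the identity and has its endpoints in $P$. For $g\in\GL(d,\R)$, let $\mu_1(g)\geqslant\dots\geqslant\mu_d(g)$ and $\lambda_1(g)\geqslant\dots\geqslant\lambda_d(g)$ be the logarithms of the singular values and of the moduli of the eigenvalues. The main theorem of \cite{Wang} says that the following conditions on $\rho:\Gamma\to\GL(d,\R)$ are equivalent and open.
\begin{itemize}
\item[(1).] $\rho$ is $k$-Anosov over $S_P$;
\item[(2).] The flat bundle of $\rho$ has a $k$-dominated splitting over $S_P$;
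\item[(3).] There are $c,C>0$ with $(\mu_k-\mu_{k+1})(\rho(w))\geqslant c|w|-C$ for all $w\in\Gamma_P^+$;
\item[(4).] $\rho$ has a continuous, transverse, strongly dynamics preserving pair of limit maps on $P$.
\end{itemize}

This list contains no condition on periodic orbits. When $P=\partial^{(2)}\Gamma$, Kassel--Potrie \cite{KP} showed that a uniform eigenvalue gap can be added to it. A general subflow need not have periodic orbits at all, but the example that motivated the theory is defined by them. Let $F_n$ be the free group of rank $n\geqslant2$, and let $P$ be the closure of the set of pairs $(\gamma^+,\gamma^-)$ with $\gamma$ \emph{primitive}, that is, part of a basis. We call $S_P$ the \emph{primitive subflow}. The representations satisfying (1)--(4) for this $P$ are the \emph{$k$-primitive-stable} representations, which go back to Minsky \cite{Min}. Writing $\Vert\gamma\Vert$ for the cyclically reduced length, we say that $\rho$ is \emph{$k$-primitive-displacing} if
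\begin{itemize}
\item[(5).] There is $c>0$ with $(\lambda_k-\lambda_{k+1})(\rho(\gamma))\geqslant c\Vert\gamma\Vert$ for all primitive $\gamma$.
\end{itemize}

It is immediate that (3) implies (5). The converse has been studied for $n=2$ and targets of rank one. For $\PSL(2,\mathbb C)$, condition (5) is then equivalent to the conditions of Bowditch \cite{Bow} and Tan--Wong--Zhang \cite{TWZ}, and Lee--Xu \cite{LX} and Series \cite{Ser} proved that it implies primitive stability. Schlich extended this to actions of $F_2$ on Gromov hyperbolic visibility spaces \cite{Sch1}, and proved an analogue for the four-punctured sphere \cite{Sch2}. See also Fl\'echelles \cite{Fle} and the survey \cite{CMS}. These proofs use the description of the relevant elements by the Farey graph. For general $n$, primitive stability is understood for discrete and faithful representations into $\PSL(2,\mathbb C)$ by Jeon--Kim--Ohshika--Lecuire \cite{JKOL}. To our knowledge, the converse was undecided for every $n\geqslant 3$, and for every $d\geqslant3$. The method of \cite{KP} does not apply, since primitive words cannot be freely concatenated.

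We settle the question for all $n$, $d$ and $k$.

\begin{theorem}\label{MT1}
Let $n,d\geqslant2$ and $1\leqslant k\leqslant d-1$, and let $S_P$ be the primitive subflow of $F_n$.
\begin{itemize}
\item[(a).] If $d=2$ or $(n,d)=(2,3)$, then conditions (1)--(5) are equivalent for every representation $\rho:F_n\to\GL(d,\R)$.
\item[(b).] In every other case, there is a representation $\rho:F_n\to\GL(d,\R)$ that satisfies (5) and is not $k$-Anosov over $S_P$.
\end{itemize}
\end{theorem}

For $n=2$ and arbitrary $d$, we also identify exactly what must be added to (5); see Theorem \ref{ranktwo}. For $n\geqslant3$ and $d=2$, we prove a more general statement. Let $F_n$ act by isometries on a geodesic Gromov hyperbolic space $X$ through $\rho$. Fix $o\in X$, and let $\ell(g)=\lim_m d(o,g^mo)/m$ denote the stable translation length. We do not assume that $X$ is proper or that $\rho$ is discrete.

\begin{theorem}\label{MT2}
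For $n\geqslant3$, the following are equivalent.
\begin{itemize}
\item[(i).] $\rho$ is primitive-stable: the orbit map sends the axes of the primitive elements to uniform quasi-geodesics;
\item[(ii).] $\rho$ is primitive-displacing: there is $c>0$ with $\ell(\rho(\gamma))\geqslant c\Vert\gamma\Vert$ for all primitive $\gamma$;
\item[(iii).] The orbit map is a quasi-isometric embedding on each proper free factor, and for each $L$ only finitely many conjugacy classes of primitive elements satisfy $\ell(\rho(\gamma))\leqslant L$.
\end{itemize}
\end{theorem}

Condition (iii) is an analogue of Bowditch's conditions. It asks for no uniformity over the free factors and for no rate of growth.

Minsky \cite{Min} proved that the primitive-stable characters into $\PSL(2,\mathbb C)$ form a domain of discontinuity for $\mathrm{Out}(F_n)$, and asked whether it is the maximal one. Theorem \ref{MT2} gives a partial answer.

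\begin{corollary}\label{MC}
Let $n\geqslant3$. Let $\Omega\subset\mathrm{Hom}(F_n,\PSL(2,\mathbb C))$ be the interior of the set of representations under which all primitive elements are loxodromic. Then the set $\mathcal{PS}$ of primitive-stable representations is a union of connected components of $\Omega$. The character of a point of $\partial\mathcal{PS}$ lies in no invariant open set on which $\mathrm{Out}(F_n)$ acts properly discontinuously.
\end{corollary}

\begin{remark}
We do not exclude domains of discontinuity disjoint from the closure of $\mathcal{PS}$, so Minsky's question is not fully answered here. Nor do we treat the analogue of Theorem \ref{MT1} for the simple Anosov representations of surface groups of Tholozan--Wang \cite{TW}.
\end{remark}

Section \ref{prelim} collects the preliminaries. In Section \ref{sechyp}, we prove Theorem \ref{MT2} and Corollary \ref{MC}. In Section \ref{sectwo}, we treat $F_2$ and obtain Theorem \ref{MT1} (a). In Section \ref{secex}, we construct the examples that prove Theorem \ref{MT1} (b).

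\section{Preliminaries}\label{prelim}

\subsection{Primitive segments}

Fix a basis $a_1,\dots,a_n$ of $F_n$, and call the elements of $S=\{a_i^{\pm1}\}$ \emph{letters}. For a cyclically reduced word $\gamma$, let $\gamma^\infty$ be the bi-infinite periodic word $\cdots\gamma\gamma\cdots$. A \emph{primitive segment} is a finite subword of $\gamma^\infty$ for a cyclically reduced primitive $\gamma$. Since the Cayley graph is a tree, $\Gamma_P^+$ is the set of primitive segments. So $\rho$ is $k$-primitive-stable if and only if there are $c,C>0$ such that
\begin{equation}\label{stable}
(\mu_k-\mu_{k+1})(\rho(w))\geqslant c|w|-C
\end{equation}
for all primitive segments $w$. Applying this to $\gamma^m$ and letting $m\to\infty$ gives (5). Both conditions are independent of the basis. As the inverse of a primitive element is primitive, both are unchanged when $k$ is replaced by $d-k$.

Let $U_k(g)$ be the sum of the $k$ longest axes of the image of the unit ball under $g$, when $\mu_k(g)>\mu_{k+1}(g)$. We use the following consequence of \cite[Theorems 1.1 and 1.2]{Wang}.

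\begin{proposition}\label{transv}
Let $\rho$ be $k$-primitive-stable. Let $(x,y)\in P$, where $x,y$ are infinite reduced words with different first letters, and let $x_m,y_m$ be their prefixes of length $m$. Then $U_k(\rho(x_m))$ and $U_{d-k}(\rho(y_m))$ converge to transverse subspaces.
\end{proposition}

The \emph{Whitehead graph} of a cyclically reduced word $\gamma$ has vertex set $S$, and has an edge between $x$ and $y^{-1}$ whenever $xy$ occurs in $\gamma^\infty$.

\begin{lemma}[Whitehead \cite{Wh}]\label{whitehead}
If $\gamma$ is primitive, then its Whitehead graph is disconnected or has a cut vertex.
\end{lemma}

\subsection{Hyperbolic spaces}\label{prelimhyp}

Given $X$ as in Theorem \ref{MT2}, form the graph whose vertices are the points of $X$, with an edge between distinct points at distance at most $1$. It is equivariantly quasi-isometric to $X$, so we may assume that $X$ is a connected graph on which $F_n$ acts by automorphisms. Let $(y\cdot z)_x$ denote the Gromov product. Choose an integer $\delta\geqslant 1$ such that
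$$(y\cdot z)_x\geqslant\min\{(y\cdot w)_x,(w\cdot z)_x\}-\delta$$
always holds, and such that triangles are $\delta$-thin: the points of $[x,y]$ and $[x,z]$ at distance $t\leqslant(y\cdot z)_x$ from $x$ are within $\delta$ of each other.

A \emph{path} is a sequence of vertices $x_i$ with $d(x_i,x_{i+1})\leqslant1$. For $c\geqslant1$, it is \emph{$c$-straight} if $d(x_i,x_j)\geqslant|i-j|/c-c$ for all $i,j$. We use the following standard facts, whose constants also depend on $\delta$; see \cite[Chapter 3]{CDP} for the first two.
\begin{itemize}
\item[(H1).] A finite $c$-straight path is at Hausdorff distance at most $R(c)$ from any geodesic joining its endpoints.
\item[(H2).] For each $c$ there are $L(c)$ and $c'$ such that a path is $c'$-straight if all its subpaths of length at most $L(c)$ are $c$-straight.
\item[(H3).] If an isometry $h$ has $\ell(h)\geqslant1/c$ and moves both $x$ and $y$ by at most $D$, then $y$ is within $R'(c,D)$ of $\langle h\rangle x$.
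\item[(H4).] For each $c$ there is $c''\geqslant c$ with the following property. A concatenation of $c$-straight paths with successive endpoints $m_i$ is $c''$-straight if $d(m_i,m_{i+1})\geqslant c''$ and $(m_{i-1}\cdot m_{i+1})_{m_i}\leqslant2\delta$ for all $i$.
\end{itemize}
Fact (H3) holds because the two orbits are quasi-geodesics with controlled constants, at finite distance from each other. For (H4), let $u,u'$ lie on the two pieces that meet at $m_i$. By (H1), $d(u,u')\geqslant d(u,m_i)+d(m_i,u')-4\delta-4R(c)$, so (H2) applies.

\subsection{Products of matrices}

The next lemma is a simple form of the avalanche principle of Goldstein--Schlag \cite{GS}. We apply it in exterior powers, using $(\mu_1-\mu_2)(\wedge^kg)=(\mu_k-\mu_{k+1})(g)$.

\begin{lemma}\label{AP}
Let $0<\eta\leqslant1$. Let $g_i=r_i(p_i\otimes f_i+E_i)$, $1\leqslant i\leqslant N$, be invertible matrices, where $r_i>0$, $p_i$ is a unit vector and $f_i$ is a unit covector. Suppose $\Vert E_i\Vert\leqslant\kappa_i\leqslant\eta^2/100$ and $|f_i(p_{i+1})|\geqslant\eta$. Then $g=g_1\cdots g_N$ satisfies
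$$\Vert g\Vert\geqslant\prod_i\frac{\eta r_i}{4},\qquad e^{-(\mu_1-\mu_2)(g)}\leqslant\prod_i\frac{32\kappa_i}{\eta^2}.$$
The hypotheses hold, with $r_i=\Vert g_i\Vert$ and $\kappa_i=\eta^2/100$, whenever
\begin{equation}\label{APnorm}
e^{-(\mu_1-\mu_2)(g_i)}\leqslant\eta^2/100\quad\text{and}\quad\Vert g_ig_{i+1}\Vert\geqslant2\eta\Vert g_i\Vert\Vert g_{i+1}\Vert.
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ be a unit vector with $|f_i(z)|\geqslant\eta/2$. Then $g_iz=r_if_i(z)(p_i+y)$ with $|y|\leqslant\eta/50$. Hence $|g_iz|\geqslant\eta r_i/4$ and $|f_{i-1}(g_iz)|\geqslant(\eta/2)|g_iz|$. Starting from a unit vector with $f_N(z)=1$ gives the first inequality. The second follows from the first and $\Vert\wedge^2g_i\Vert\leqslant2\kappa_ir_i^2$. For the last statement, use the singular value decomposition and $\Vert g_ig_{i+1}\Vert\leqslant r_ir_{i+1}(|f_i(p_{i+1})|+3\eta^2/100)$.
\end{proof}

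\section{Primitive-displacing actions on hyperbolic spaces}\label{sechyp}

In this section we prove Theorem \ref{MT2}, so $n\geqslant3$. It is clear that (i) implies (ii). Assume (ii). The second half of (iii) is immediate. Let $A$ be a proper free factor, and extend a basis of $A$ to a basis of $F_n$ that contains some $t\notin A$. For $g\in A$, the element $gt$ is primitive and cyclically reduced in this basis. Hence
$$d(o,\rho(g)o)\geqslant\ell(\rho(gt))-d(o,\rho(t)o)\geqslant c_A|g|-C_A$$
with $c_A>0$, which proves (iii).

It remains to show that (iii) implies (i). We assume (iii) until the end of Section \ref{secproof2}. Constants may depend on $\rho$, $n$ and $\delta$.

We use graphs of minimal length mapped to $X$. The idea of analyzing such graphs through their subgraphs of short edges is taken from Kapovich--Weidmann \cite{KW} and Souto \cite{Sou}. The additional step here is to minimize only among the graphs in which a given primitive element is already quasi-geodesic, and to shorten such a graph without worsening the quasi-geodesic constant.

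\subsection{Carriers}

\begin{definition}
A \emph{carrier} for a free factor $A$ of $F_n$ is a simplicial tree $T$ with a free cocompact action of $A$, together with an equivariant map $f$ from the vertices of $T$ to those of $X$ that sends adjacent vertices to points at distance at most $1$. Its \emph{volume} $\vol(T)$ is the number of edges of $T/A$. It is \emph{$c$-straight} if $f$ maps every segment of $T$ to a $c$-straight path.
\end{definition}

\begin{lemma}\label{bounded}
Fix $V\geqslant1$, and let $T$ be a carrier for a free factor $A$ with $\vol(T)\leqslant V$.
\begin{itemize}
\item[(1).] There are a vertex $v$ and a basis $B$ of $A$ such that $|g|_B\leqslant d_T(v,gv)\leqslant2V|g|_B$ for all $g\in A$, and such that $B$ is conjugate to a member of a finite list depending only on $V$.
\item[(2).] There is $c_0=c_0(V)$ such that, if $A$ is proper, then $T$ is $c_0$-straight and $\ell(\rho(g))\geqslant1/c_0$ for all $g\in A\setminus\{1\}$.
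\end{itemize}
\end{lemma}

\begin{proof}
(1). Take the basis given by a base vertex and a spanning tree of $T/A$. The inequalities are clear. For distinct $s,s'\in B$, the elements $s$ and $ss'$ are primitive in $F_n$, and their images have translation length at most $4V$. By (iii), $\Vert s\Vert$ and $\Vert ss'\Vert$ are bounded in terms of $V$. If the axes of $s$ and $s'$ in the Cayley tree are disjoint, then $\Vert ss'\Vert$ exceeds twice the distance between them. So these axes are pairwise at bounded distance. By the Helly property for subtrees, some vertex is at bounded distance from all of them. Conjugating this vertex to the identity makes the elements of $B$ words of bounded length.

(2). If $A$ is trivial, then $T$ has diameter at most $V$. Otherwise, by (1) and (iii), there is $C=C(V)$ such that $\ell(\rho(g))\geqslant|g|_B/C$ for all $g\in A$ that are cyclically reduced in $B$. This gives the bound on $\ell$. For any $g\in A$ there is $s\in B\cup B^{-1}\cup\{1\}$ such that $gs$ is cyclically reduced and $|gs|_B\geqslant|g|_B$. Therefore
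$$d(f(v),f(gv))\geqslant\ell(\rho(gs))-2V\geqslant d_T(v,gv)/(2VC)-2V.$$
Every vertex is within $V$ of $Av$, so $T$ is uniformly straight.
\end{proof}

\subsection{Minimal carriers for proper free factors}

A \emph{marked carrier} is a carrier with one or two marked vertices, which may coincide. It is \emph{minimal} if it has least volume among the carriers for the same group whose marked vertices have the same images in $X$.

\begin{proposition}\label{minimal}
There is $c_1$ such that every minimal marked carrier for every proper free factor is $c_1$-straight.
\end{proposition}

\begin{proof}
Let $(Y,f)$ be such a carrier for $A$. Call a vertex \emph{natural} if it has valence at least $3$ or is a translate of a marked vertex. By minimality, all other vertices have valence $2$. The natural vertices cut $Y$ into \emph{natural edges}. Since $A$ has rank less than $n$, an Euler characteristic count shows that there are fewer than $3n$ orbits of natural edges.

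We use one consequence of minimality.
\begin{itemize}
\item[$(*)$] Let $\sigma=[p,q]$ be a segment of length $|\sigma|\geqslant2$ in a natural edge. Let $p'$ be a vertex joined to $p$ by a path that contains no translate of an edge of $\sigma$. Then $d(f(p'),f(q))\geqslant|\sigma|$.
\end{itemize}
Indeed, we can delete the orbit of the interior of $\sigma$ and equivariantly join $p'$ to $q$ by a segment of length $\max\{1,d(f(p'),f(q))\}$. In $Y/A$, this slides one end of an arc along a path in its complement, so the result is again a marked carrier for $A$. Taking $p'=p$, we see that $f$ is geodesic on each natural edge of length at least $2$.

For $K\geqslant1$, put
$$c=c_0(3nK),\qquad t_1=R(c)+\delta,\qquad D=2t_1+\delta.$$
Choose an integer $t_2>\max\{D+2\delta,R'(c,D+2\delta)\}$, and put
$$b=2D+2t_2,\qquad\Phi(K)=\max\{K+1,\,2t_2,\,L(c+b)\}.$$
Define $K_0=1$ and $K_{j+1}=\Phi(K_j)$. For some $j<3n$, no natural edge has length in $(K_j,K_{j+1}]$. Set $K=K_j$. Call a natural edge \emph{short} if its length is at most $K$, and \emph{long} otherwise. A \emph{cluster} is a component of the union of the natural vertices and the short edges. A cluster $Z$ is a carrier of volume at most $3nK$ for its stabilizer, which is a free factor of $A$. By Lemma \ref{bounded}, $Z$ is $c$-straight.

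\smallskip
\emph{Step 1.} Let $e=[v,w]$ be a long edge with $v\in Z$. By $(*)$,
\begin{equation}\label{closest}
d(f(v'),f(w))\geqslant|e|\quad\text{for all vertices }v'\in Z.
\end{equation}
Let $t=(f(w)\cdot f(v'))_{f(v)}$. The point of $[f(v),f(v')]$ at distance $t$ from $f(v)$ is within $|e|-t+\delta$ of $f(w)$, and within $R(c)$ of $f(Z)$. Thus \eqref{closest} gives
\begin{equation}\label{step1}
(f(w)\cdot f(v'))_{f(v)}\leqslant t_1.
\end{equation}

\emph{Step 2.} Let $e=[v,w]$ and $e'=[v',w']$ be distinct oriented long edges with $v,v'\in Z$. Write $x,y,x',y'$ for the images of $v,w,v',w'$. We claim that
\begin{equation}\label{step2}
d(x,x')\leqslant D\quad\Longrightarrow\quad(y\cdot y')_x<t_2.
\end{equation}
Suppose not. Let $u\in e$ and $u'\in e'$ be at distance $t_2$ from $v$ and $v'$. Then $f(u)$ is within $\delta$ of the point of $[x,y']$ at distance $t_2$ from $x$. Since $t_2\geqslant d(x,x')$, that point is within $\delta$ of the point of $f(e')$ at the same distance from $y'$. The latter is within $D$ of $f(u')$. Hence
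$$d(f(u),f(u'))\leqslant D+2\delta<t_2.$$

Assume first that $e'$ is not a translate of $e$ as an oriented edge. The path from $u$ through $v$ to $v'$ then contains no translate of an edge of $[v',u']$. This includes the case where $e'$ is a translate of the reverse of $e$, because $|e|>2t_2$. This contradicts $(*)$ for $\sigma=[v',u']$ and $p'=u$.

So $e'=ge$ with $g\neq1$. Then $g$ stabilizes $Z$, and $\rho(g)$ moves $x$ and $f(u)$ by at most $D+2\delta$. By Lemma \ref{bounded} and (H3), $d(f(u),f(Z))\leqslant R'(c,D+2\delta)<t_2$. This contradicts \eqref{closest}, and proves \eqref{step2}.

\smallskip
\emph{Step 3.} With the notation of Step 2, we show that
\begin{equation}\label{step3}
d(y,y')\geqslant|e|+d(x,x')+|e'|-b.
\end{equation}
If $d(x,x')\leqslant D$, this follows from \eqref{step2} and $d(x,y')\geqslant|e'|-D$. If $d(x,x')>D$, then \eqref{step1} gives $(x\cdot y)_{x'}>t_1+\delta$ and $(x\cdot y')_{x'}\leqslant t_1$. By hyperbolicity, $(y\cdot y')_{x'}\leqslant t_1+\delta$. Together with $d(y,x')\geqslant|e|+d(x,x')-2t_1$, this gives \eqref{step3}.

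A segment of $Y$ of length at most $K_{j+1}$ contains no whole long edge. It therefore lies in one long edge, or consists of a segment in a cluster with parts of at most two long edges at its ends. By \eqref{step1}, \eqref{step3} and the straightness of clusters, its image is $(c+b)$-straight. Since $K_{j+1}\geqslant L(c+b)$, (H2) shows that $Y$ is straight with a constant depending only on $j$. Take the largest of these $3n$ constants.
\end{proof}

\subsection{Proof of Theorem \ref{MT2}}\label{secproof2}

If the orbit map is a quasi-isometric embedding of $F_n$, then (i) holds. We assume that it is not.

Let $c_2$ be the constant that (H4) associates to $c_1+2$. Fix a primitive element $\gamma$. Call a carrier for $F_n$ \emph{good} if it maps the axis of $\gamma$ to a $c_2$-straight path. Good carriers exist: take a minimal marked carrier for a free factor of rank $n-1$ containing $\gamma$, and add a loop to its quotient graph for the last generator. Let $(T,f)$ be a good carrier of least volume. Its quotient has no vertex of valence $1$, so the vertices of valence at least $3$ cut it into at most $3n-3$ natural edges.

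\begin{lemma}\label{goodbounded}
The lengths of these natural edges are bounded independently of $\gamma$.
\end{lemma}

\begin{proof}
Let $E$ be a natural edge of $T$, and let $D$ be the distance between the images of its endpoints. We derive a contradiction when $|E|$ is large. The lower bounds that we require depend only on $c_1$, $c_2$ and $\delta$.

If the axis of $\gamma$ crosses a translate of $E$, then $D\geqslant|E|/c_2-c_2$. If it does not, then $D=|E|$ by minimality. So $D$ is large. Equivariantly replace $E$ by a segment of length $D$ that is mapped to a geodesic. We get a carrier $T_1$ with $\vol(T_1)\leqslant\vol(T)$. The axis of $\gamma$ in $T_1$ is obtained from a $c_2$-straight path by replacing disjoint subpaths with geodesics. By (H1), it is $c_3$-straight, where $c_3$ depends only on $c_2$ and $\delta$.

Let $e_0$ be a middle edge of the new segment. Removing the orbit of the interior of $e_0$ cuts $T_1$ into one or two orbits of trees, which we call \emph{pieces}. Their stabilizers are proper free factors, since $T_1/F_n$ has no vertex of valence $1$. In one piece of each orbit, mark a representative of each orbit of endpoints of removed edges. Replace these pieces by minimal marked carriers with the same images of the marked vertices, extend equivariantly, and put the removed edges back. This gives a carrier $T_2$ for $F_n$ with $\vol(T_2)\leqslant\vol(T_1)$. Collapsing the pieces of $T_1$ or of $T_2$ yields the same tree.

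We claim that $T_2$ is good. If the axis of $\gamma$ lies in a piece, this follows from Proposition \ref{minimal}. Otherwise, the axes in $T_1$ and $T_2$ cross the same translates of $e_0$ in the same order. Let $m_i\in X$ be the images of the initial vertices of these crossings. Since the axis in $T_1$ is $c_3$-straight,
$$d(m_i,m_{i+1})\geqslant(D-1)/c_3-c_3\geqslant c_2.$$
Moreover, $m_i$ is within $1$ of the midpoint of a geodesic of length $D$ whose endpoints are within $R(c_3)$ of $[m_{i-1},m_{i+1}]$. As $D$ is large and quadrilaterals are $2\delta$-slim, $m_i$ is within $2\delta$ of $[m_{i-1},m_{i+1}]$. Hence $(m_{i-1}\cdot m_{i+1})_{m_i}\leqslant2\delta$. In $T_2$, the part of the axis from $m_i$ to $m_{i+1}$ is one edge followed by a segment of a minimal marked carrier, so it is $(c_1+2)$-straight. By (H4), $T_2$ is good.

The choice of $T$ now forces $\vol(T_2)=\vol(T_1)$. So the pieces of $T_1$ were already minimal, and they are $c_1$-straight. A segment of $T_1$ of length at most $D/3$ lies in a piece or in a translate of the new geodesic segment. If $D/3\geqslant L(c_1)$, then (H2) shows that $T_1$ is quasi-isometrically embedded in $X$. This contradicts our assumption on $\rho$.
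\end{proof}

From now on, ``bounded'' means bounded independently of $\gamma$. By Lemma \ref{goodbounded}, $\vol(T)$ is bounded. Apply Lemma \ref{bounded} (1). After translating $v$, the basis $B$ belongs to a fixed finite list. So $g\mapsto gv$ is a quasi-isometry with bounded constants from $F_n$ to $T$. It sends the axis of $\gamma$ into a bounded neighborhood of the axis of $\gamma$ in $T$. Since $T$ is good, $g\mapsto\rho(g)f(v)$ sends the axis of $\gamma$ to a quasi-geodesic with bounded constants.

It remains to bound $d(o,f(v))$. Both $\rho(a_1)$ and $\rho(a_2)$ move $f(v)$ by a bounded amount. By (H3), $f(v)$ is at bounded distance from $\rho(a_1^i)o$ and from $\rho(a_2^j)o$ for some $i,j$. Since $n\geqslant3$, the free factor $\langle a_1,a_2\rangle$ is proper, so it is quasi-isometrically embedded. Thus $i$ and $j$ are bounded, and so is $d(o,f(v))$. This proves (i).\qed

\subsection{The boundary of the primitive-stable set}

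\begin{proof}[Proof of Corollary \ref{MC}]
The set $\mathcal{PS}$ is open \cite{Min}, so it is contained in $\Omega$. For each primitive $\gamma$, the function $\rho\mapsto\ell(\rho(\gamma))$ is positive and pluriharmonic on $\Omega$. If $\rho$ and $\rho'$ lie in the same component of $\Omega$, Harnack's inequality gives $C$ such that $\ell(\rho'(\gamma))\geqslant\ell(\rho(\gamma))/C$ for all primitive $\gamma$. So $\rho'$ is primitive-displacing if $\rho$ is. The first statement now follows from Theorem \ref{MT2}.

In particular, a point $\rho\in\partial\mathcal{PS}$ is not in $\Omega$. It is therefore a limit of representations $\rho_m$ with $\tr^2\rho_m(\gamma_m)\in[0,4]$ for some primitive $\gamma_m$. The squared trace of $\gamma_m$ is a nonconstant holomorphic function, hence an open map. So we may assume that $\rho_m(\gamma_m)$ has finite order $N$. Take a basis containing $\gamma_m$, and let $t$ be another of its elements. The automorphism $t\mapsto t\gamma_m^N$ fixes $\rho_m$ and has infinite order in $\mathrm{Out}(F_n)$. Thus the character of $\rho$ is a limit of characters with infinite stabilizers.
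\end{proof}

\section{The free group of rank two}\label{sectwo}

Let $F_2=\langle a,b\rangle$, and let $\rho:F_2\to\GL(d,\R)$ be $k$-primitive-displacing. For primitive $u$, the matrix $\rho(u)$ has an attracting $k$-plane $U^+(u)$ and a complementary invariant subspace $U^-(u)$.

\begin{theorem}\label{ranktwo}
The representation $\rho$ is $k$-primitive-stable if and only if $\rho(v)U^+(u)$ is transverse to $U^-(u)$ for every basis $(u,v)$ of $F_2$. This transversality always holds when $d\leqslant3$.
\end{theorem}

We recall some facts from \cite{OZ} and \cite[Chapter 2]{Lot}. The \emph{mechanical word} of slope $\alpha\in[0,1]$ and phase $\theta\in[0,1)$ has $i$-th letter $a$ or $b$ according as $\lfloor\theta+(i+1)\alpha\rfloor-\lfloor\theta+i\alpha\rfloor$ is $0$ or $1$. For $\alpha=p/q$ in lowest terms, it is $w^\infty$ for a primitive $w$ of length $q$. Up to conjugation and replacing generators by their inverses, all primitive elements arise in this way. For irrational $\alpha$, the mechanical words have exactly $m+1$ subwords of each length $m$. For fixed $m$, these subwords do not change when $\alpha$ is slightly perturbed.

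Call $\alpha$ \emph{regular} if \eqref{stable} holds, with uniform constants, on the subwords of the mechanical words whose slopes are rational and close to $\alpha$. By compactness, it is enough to show that all $\alpha\in[0,1]$ are regular, for each choice of signs of the generators.

The next proof combines the avalanche principle with the abundance of squares in mechanical words. It is close in spirit to Damanik--Lenz's work on $\mathrm{SL}(2,\R)$-cocycles \cite{DL}.

\begin{lemma}\label{irrational}
Every irrational $\alpha$ is regular.
\end{lemma}

\begin{proof}
Put $\omega_j(u)=\log\Vert\wedge^j\rho(u)\Vert$, with $\omega_0=0$. Let $\chi_1\geqslant\dots\geqslant\chi_d$ be the Lyapunov exponents of $\rho$ over the uniquely ergodic subshift of slope $\alpha$, and let $\chi^{(j)}=\chi_1+\dots+\chi_j$. By subadditivity, the mean over $\theta$ of $\omega_j$ of the subword in $m$ given consecutive positions is at least $m\chi^{(j)}$. By the uniform upper bound of Furman \cite{Fur}, there is a function $0\leqslant e(q)=o(q)$ such that
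\begin{equation}\label{upper}
\omega_j(u)\leqslant\chi^{(j)}|u|+e(q)
\end{equation}
for all $j$ and all subwords $u$ of slope $\alpha$ with $|u|\leqslant2q$.

By Hurwitz's theorem, there are reduced fractions $p/q$ with $q\to\infty$ and $|\alpha-p/q|<1/(\sqrt5q^2)$. We have $\lfloor\theta+i\alpha\rfloor=\lfloor\theta+ip/q\rfloor$ for all $|i|\leqslant q$, except on a set of phases of measure at most $q(q+1)|\alpha-p/q|$. This is less than $1/2$ for large $q$. Outside that set, the subword $u_\theta$ in positions $-q,\dots,q-1$ is the square of a primitive word of length $q$. The function
$$\theta\mapsto\sum_{j=1}^d\big(2q\chi^{(j)}+e(q)-\omega_j(u_\theta)\big)$$
has nonnegative terms and mean at most $d\,e(q)$. So it is at most $2d\,e(q)$ at some phase for which $u_\theta=w^2$, with $w$ primitive of length $q$. Now let $u$ be a subword of $w^2$, and apply \eqref{upper} to the prefix and suffix that surround it. By subadditivity,
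\begin{equation}\label{twosided}
\omega_j(u)=\chi^{(j)}|u|+o(q),
\end{equation}
uniformly in $u$ and $j$. In particular, $\mu_j(\rho(u))=\chi_j|u|+o(q)$.

Suppose $\chi_k=\chi_{k+1}$. Let $\{i+1,\dots,j\}$ be the set of indices $l$ with $\chi_l=\chi_k$. For $l\in\{i,j\}$, we claim that
$$(\lambda_1+\dots+\lambda_l)(\rho(w))=q\chi^{(l)}+o(q).$$
This is clear if $l$ is $0$ or $d$. Otherwise $\chi_l>\chi_{l+1}$. By \eqref{twosided}, the constant sequence $\wedge^l\rho(w)$ satisfies \eqref{APnorm} with $\eta=e^{-o(q)}$, and Lemma \ref{AP} gives the claim. For every $l$, the left side is at most $\omega_l(w)=q\chi^{(l)}+o(q)$. Hence $\lambda_{i+1}(\rho(w))\leqslant q\chi_k+o(q)$ and $\lambda_j(\rho(w))\geqslant q\chi_k-o(q)$. It follows that $(\lambda_k-\lambda_{k+1})(\rho(w))=o(q)$, which contradicts (5). So $\chi_k>\chi_{k+1}$.

The $q$ cyclic conjugates of $w$ are distinct. So are their prefixes of length $q-1$, since the last letter is determined by counting letters. Therefore $w^2$ contains all $q$ subwords of slope $\alpha$ and length $q-1$. Let $m=\lfloor(q-1)/2\rfloor$ and fix a large $q$. If a mechanical word has slope close enough to $\alpha$, then \eqref{twosided} applies to all its subwords of length $m$ and $2m$. The images of its consecutive blocks of length $m$ under $\wedge^k\rho$ thus satisfy \eqref{APnorm}. Lemma \ref{AP} gives \eqref{stable} on unions of blocks, and hence on all subwords.
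\end{proof}

\begin{lemma}\label{rational}
If the transversality in Theorem \ref{ranktwo} holds, then every rational $\alpha$ is regular.
\end{lemma}

\begin{proof}
Consider the slopes on one side of $\alpha$. The periods of the words of slope $\alpha$ and of a Farey neighbor on that side can be chosen to form a basis $(u,v)$ of positive words. Every mechanical word of intermediate rational slope is a concatenation of copies of $u$ and $v$. As the slope tends to $\alpha$, the least number of copies of $u$ between two copies of $v$ tends to infinity.

Let $U=\wedge^k\rho(u)$ and $W=\wedge^k\rho(v)$, and let $r$ be the spectral radius of $U$. Up to sign, $U^i/r^i$ converges to a rank one projection $\pi$. The transversality means that $\pi W\pi\neq0$. So there are $C$ and $\vartheta<1$ such that, for all $i,j\geqslant0$,
$$C^{-1}r^{i+j}\leqslant\Vert U^iWU^j\Vert\leqslant Cr^{i+j},\qquad\Vert\wedge^2(U^iWU^j)\Vert\leqslant C(\vartheta r^2)^{i+j}.$$
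The same bounds hold without $W$. Cut the word into blocks of $m$ letters from $\{u,v\}$. For slopes close enough to $\alpha$, two consecutive blocks contain at most one $v$. If $m$ is large, \eqref{APnorm} then holds with $\eta$ independent of $m$, and Lemma \ref{AP} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ranktwo}]
Sufficiency follows from the two lemmas. For necessity, work in the basis $(u,v)$. The elements $u^mv$ are primitive, so $(vu^+,u^-)\in P$, and Proposition \ref{transv} applies.

Now let $d\leqslant3$. By the symmetry between $k$ and $d-k$, (5) holds at every index, and we may take $k=1$. Diagonalize $\rho(u)$ and write $\nu_i=\lambda_i(\rho(u))$, so that $\nu_1>\dots>\nu_d$. Let $W=\rho(v)$ and $g_m=\rho(u^mv)$. We must show that $W_{11}\neq0$. By (5), all eigenvalue gaps of $g_m$ tend to infinity. Hence
$$\lambda_1(g_m)=\log|\tr g_m|+o(1),\qquad-\lambda_d(g_m)=\log|\tr g_m^{-1}|+o(1).$$
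Suppose $W_{11}=0$. Then $\lambda_1(g_m)\leqslant m\nu_2+O(1)$. If $d=2$, this contradicts $\log|\det g_m|=m(\nu_1+\nu_2)+O(1)$. Let $d=3$. If $(W^{-1})_{33}\neq0$, then $\lambda_3(g_m)=m\nu_3+O(1)$. So $(\lambda_1+\lambda_2)(g_m)=m(\nu_1+\nu_2)+O(1)$, which is again a contradiction. If $(W^{-1})_{33}=0$, then $\lambda_3(g_m)\geqslant m\nu_2-O(1)\geqslant\lambda_1(g_m)-O(1)$, and the gaps are bounded. This too is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1} (a)]
For $n=2$, use Theorem \ref{ranktwo}. For $n\geqslant3$ and $d=2$, apply Theorem \ref{MT2} to the action of $\GL(2,\R)$ on $\mathbb H^2$. For the standard base point, $d(o,go)=(\mu_1-\mu_2)(g)$ and $\ell(g)=(\lambda_1-\lambda_2)(g)$.
\end{proof}

\section{Examples}\label{secex}

Call $(d,k)$ \emph{exceptional} for $F_n$ if some representation $F_n\to\GL(d,\R)$ is $k$-primitive-displacing but not $k$-primitive-stable.

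\subsection{Examples of rank two}

\begin{example}\label{dihedral}
The pairs $(4,1)$, $(4,2)$ and $(5,2)$ are exceptional for $F_2$.

Let $\tau:F_2\to\mathrm{SL}(2,\R)$ be a Schottky representation, and put $t(\gamma)=\lambda_1(\tau(\gamma))$. Choose $l>t(a)$ that is not a value of $t$, and define
$$\rho_0(a)=\begin{pmatrix}e^l&0\\0&e^{-l}\end{pmatrix},\qquad\rho_0(b)=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
The image of $\rho_0$ is an infinite dihedral group. A member of a generating pair of this group is an involution or $\rho_0(a)^{\pm1}$. So $s(\gamma)=\lambda_1(\rho_0(\gamma))$ is $0$ or $l$ for every primitive $\gamma$. Since $t$ is comparable to $\Vert\cdot\Vert$, there is $c>0$ with $|t(\gamma)-s(\gamma)|\geqslant c\Vert\gamma\Vert$ for all primitive $\gamma$. The eigenvalue gaps of $\tau\oplus\rho_0$ at index $1$, of $\tau\otimes\rho_0$ at index $2$, and of $(\tau\otimes\rho_0)\oplus\mathbf1$ at index $2$ are $|t-s|$, $2|t-s|$ and $|t-s|$. So the three representations satisfy (5).

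The singular value gaps are given by the same formulas, with $\mu_1$ in place of $\lambda_1$. Consider the primitive segments $w=a^mba^{m'}$, for which $\mu_1(\rho_0(w))=l|m-m'|$. Fix $m'$ and let $m$ increase from $m'$. The difference $\mu_1(\tau(w))-\mu_1(\rho_0(w))$ starts nonnegative and tends to $-\infty$, in steps bounded independently of $m'$. So it is uniformly bounded on arbitrarily long primitive segments, and \eqref{stable} fails.
\end{example}

\subsection{A rigid primitive line}

From now on $n\geqslant3$. We will break transversality along a line that primitive words can follow only in a very constrained way. Define $\varphi\in\mathrm{Aut}(F_n)$ by
$$\varphi(a_i)=a_{i+1}\quad(i<n),\qquad\varphi(a_n)=a_1a_2.$$
Its incidence matrix is primitive, because its graph is strongly connected with cycles of lengths $n$ and $n-1$. Taking first letters, $\varphi$ permutes $a_1,\dots,a_n$ cyclically. Taking last letters, it sends $a_1$ to $a_2$ and permutes $a_2,\dots,a_n$ cyclically. Let $\psi=\varphi^n$. The words $\psi^m(a_i)$ are prefixes of an infinite positive word $z_i$ that begins with $a_i$.

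The words $\psi^m(a_1)$ and $\psi^m(a_2)$ have different first letters and, since $n\geqslant3$, different last letters. So the primitive word $\psi^m(a_2)^{-1}\psi^m(a_1)$ is cyclically reduced as written. Letting $m\to\infty$, we obtain
\begin{equation}\label{inP}
(z_1,z_2)\in P.
\end{equation}

The next lemma uses Whitehead's lemma to constrain primitive words, as in \cite{Min}. The choice of $\varphi$ is suggested by the automorphisms with a lone axis of Mosher--Pfaff \cite{MP}.

\begin{lemma}\label{rigid}
There is $C_0\geqslant1$ with the following property. Let $\gamma$ be a cyclically reduced primitive word. Suppose that $a_i^{-1}v$ occurs in $\gamma^\infty$, where $v$ is a nonempty prefix of $z_j$. Then this occurrence extends to an occurrence of $u^{-1}v$, where $u$ is a prefix of $z_i$ with $|u|\geqslant|v|/C_0$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ consist of $a_1a_2$ and all words $a_pa_q$ with $p\geqslant2$. Starting from $a_1a_2$, follow the last letter of the image of $a_1$ and the first letter of the image of $a_2$ under the iterates of $\varphi$. Since $n-1$ and $n$ are coprime, every word of $\mathcal T$ appears in this way. As the incidence matrix is primitive, there is $m_0$ such that $\varphi^r(a_j)$ contains all the words of $\mathcal T$ for all $j$ and all $r\geqslant nm_0$.

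Suppose that $\gamma^\infty$ contains a negative letter followed by $\varphi^r(a_j)$, with $r>nm_0$. The Whitehead graph of $\gamma$ then contains the complete bipartite graph on $\{a_2,\dots,a_n\}$ and $\{a_1^{-1},\dots,a_n^{-1}\}$. This subgraph is $2$-connected, because $n\geqslant3$. The remaining vertex $a_1$ is adjacent to $a_2^{-1}$. By Lemma \ref{whitehead}, it has no other neighbor. So in $\gamma^\infty$ every $a_1$ is followed by $a_2$, and every $a_1^{-1}$ is preceded by $a_2^{-1}$.

It follows that $\gamma^\infty$ is the image of $(\gamma')^\infty$ under $\varphi$, letter by letter and without cancellation, for a cyclically reduced primitive word $\gamma'$. The words $\varphi(a_1),\dots,\varphi(a_n)$ have distinct first letters, so a positive word that follows a negative letter is decoded uniquely. Hence our occurrence comes from a negative letter followed by $\varphi^{r-1}(a_j)$ in $(\gamma')^\infty$.

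If $v$ is shorter than $\psi^{m_0+1}(a_j)$, take $u=a_i$. Otherwise, let $m$ be maximal such that $\psi^{m+m_0}(a_j)$ is a prefix of $v$, and apply the above step $nm$ times. We find that $v$ is preceded by $\psi^m(a_l)^{-1}$ for some $l$. Since $\psi^m(a_l)$ begins with $a_l$, we have $l=i$. By the Perron--Frobenius theorem, $|v|<|\psi^{m+m_0+1}(a_j)|\leqslant C_0|\psi^m(a_i)|$ for a suitable $C_0$.
\end{proof}

\subsection{Examples of rank at least three}

\begin{proposition}\label{tangency}
For $n\geqslant3$, the pairs $(3,1)$ and $(4,2)$ are exceptional for $F_n$.
\end{proposition}

\begin{proof}
Let $d\in\{3,4\}$ and $k=d-2$.

\smallskip
\emph{Step 1: choice of flags.} To each letter $x$ we attach a complete flag $V(x)=(V^l(x))_l$ in $\R^d$, with $\dim V^l(x)=l$. Define
$$\Pi(j,j')=\big(V^2(a_{j'})\cap V^{d-1}(a_j^{-1})\big)+V^{d-3}(a_j^{-1}).$$
We require the following conditions; by (G1), $\Pi(j,j')$ is a $k$-plane.
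\begin{itemize}
\item[(G0).] $V^1(a_1)\subset V^2(a_2)$.
\item[(G1).] The flags $V(a_j)$ and $V(a_i^{-1})$ are transverse for all $i,j$.
\item[(G2).] $V^k(y)$ is transverse to $V^2(y')$ for all distinct letters $y,y'$, except for $(y,y')=(a_1,a_2)$ and, when $d=4$, for $(y,y')=(a_2,a_1)$.
\item[(G3).] $V^1(a_1)\neq V^1(a_2)$. When $d=4$, also $V^2(a_1)\not\subset V^3(a_2)$.
\item[(G4).] $\Pi(j,j')$ is transverse to $V^2(y)$ for all $y\notin\{a_{j'},a_j^{-1}\}$. When $d=4$, it is also transverse to $\Pi(l,l')$ for all $l\neq j$.
\end{itemize}
The configurations satisfying (G0) form an irreducible variety, and each of the other conditions holds on a nonempty Zariski open subset of it. This is clear for (G1)--(G3). For (G4), note that as $V(a_j^{-1})$ varies alone, $\Pi(j,j')$ ranges over all $k$-planes that meet $V^2(a_{j'})$ in a line. Fix a configuration satisfying (G0)--(G4).

Let $L=C_0+1$. Let $(\nu_1,\dots,\nu_d)$ be $(-L,0,1)$ if $d=3$ and $(-L,0,1,2)$ if $d=4$. For small $\varepsilon>0$, let $\rho(a_i)$ act by $\varepsilon^{\nu_l}$ on the line $V^l(a_i)\cap V^{d-l+1}(a_i^{-1})$. Then $\rho(x)$ has attracting flag $V(x)$ and repelling flag $V(x^{-1})$ for every letter $x$. Implied constants below are independent of $\varepsilon$ and of the words involved. They are also uniform over a small neighborhood of the chosen configuration.

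\smallskip
\emph{Step 2: an exact tangency.} By (G1), $\rho(a_i)$ maps a fixed small neighborhood of each $V(a_j)$ into an $O(\varepsilon)$-neighborhood of $V(a_i)$, and contracts it by a factor $O(\varepsilon)$. So each infinite positive word $z$ has a limit flag $V(z)$, with $V(a_iz)=\rho(a_i)V(z)$. This flag is $O(\varepsilon)$-close to the flag of the first letter of $z$, and it depends continuously on the configuration. The same holds for infinite negative words.

Vary $V(a_1)$ in a family parametrized by a small closed ball in $\R^{d-2}$, so that the parameter is the position of $V^1(a_1)$ transverse to $V^2(a_2)$ in an affine chart. Choose the ball so that (G1)--(G4) persist. The position of $V^1(z_1)$ transverse to $V^2(z_2)$ is a continuous function of the parameter, and is $O(\varepsilon)$-close to the identity. By Brouwer's theorem, it vanishes somewhere when $\varepsilon$ is small. We use that parameter from now on, so
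\begin{equation}\label{exact}
V^1(z_1)\subset V^2(z_2).
\end{equation}

Let $z_-=a_1^{-1}a_1^{-1}\cdots$. For an infinite positive word $z=uz'$, let $B(z,u)$ be a matrix whose $l$-th column is a unit vector in
$$V^l(z')\cap V^{d-l+1}(u^{-1}z_-).$$
By (G1), these matrices and their inverses are uniformly bounded. By equivariance,
\begin{equation}\label{diag}
\rho(u)=B(z,\emptyset)\,D_u\,B(z,u)^{-1}
\end{equation}
with $D_u$ diagonal. The $l$-th entry of $D_u$ has modulus $\varepsilon^{\nu_l|u|}e^{O(|u|)}$. Indeed, by (G1), $\rho(a_i)$ multiplies volumes in $V^l(z')$ by a factor comparable to $\varepsilon^{\nu_1+\dots+\nu_l}$. This proves the estimate for one letter, and the general case follows by multiplication.

In particular, $U_l(\rho(u))\to V^l(z)$ as $u$ runs through the prefixes of $z$. By \eqref{exact}, $V^k(z_1)$ and $V^{d-k}(z_2)=V^2(z_2)$ are not transverse. By \eqref{inP} and Proposition \ref{transv}, $\rho$ is not $k$-primitive-stable.

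\smallskip
\emph{Step 3: words that follow the tangency.} Let $Q$ be a $k$-plane and $Q'$ a $2$-plane. Say that a reduced word $g$ has \emph{type} $(Q,Q')$ if
$$\wedge^k\rho(g)=r(p\otimes f+E),\qquad\Vert E\Vert\leqslant(C\varepsilon^{1/L})^{|g|},$$
where $C$ is a uniform constant and $r>0$. Here $p$ is a unit $k$-vector representing a plane $O(\varepsilon)$-close to $Q$, and $f$ is the wedge product with a unit $2$-vector representing a plane $O(\varepsilon)$-close to $Q'$.

A letter $x$ has type $(V^k(x),V^2(x^{-1}))$. When $d=4$, if $g$ has type $(Q,Q')$, then $g^{-1}$ has type $(Q',Q)$. This is because $\wedge^2\rho(g)^{-1}$ is proportional to the adjoint of $\wedge^2\rho(g)$ for the wedge pairing, and taking this adjoint preserves norms.

Let $u$ and $v$ be nonempty prefixes of $z_1$ and $z_2$, of lengths $s$ and $t$, with $s\leqslant C_0t$ and $t\leqslant C_0s$. Suppose that $u$ ends with $a_i$, that $v$ ends with $a_j$, and that the next letter of $z_2$ is $a_{j'}$. We claim that
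\begin{equation}\label{type}
v^{-1}u\ \text{ has type }\ \big(\Pi(j,j'),V^2(a_i^{-1})\big).
\end{equation}
By \eqref{diag},
$$\rho(v^{-1}u)=B(z_2,v)\,D_v^{-1}MD_u\,B(z_1,u)^{-1},\qquad M=B(z_2,\emptyset)^{-1}B(z_1,\emptyset).$$
The matrix $M$ is bounded, and \eqref{exact} says that $M_{l1}=0$ for $l\geqslant3$. By (G3), $|M_{21}|$ is bounded below, and so is $|M_{42}|$ when $d=4$.

For a set $I$ of $k$ indices, write $\nu(I)=\sum_{l\in I}\nu_l$. The $(I,J)$ minor of $D_v^{-1}MD_u$ has modulus
$$|\det M_{IJ}|\,\varepsilon^{N(I,J)}e^{O(s+t)},\qquad N(I,J)=s\,\nu(J)-t\,\nu(I).$$
Let $(I_0,J_0)$ be $(\{2\},\{1\})$ if $d=3$ and $(\{2,4\},\{1,2\})$ if $d=4$. Then $|\det M_{I_0J_0}|$ equals $|M_{21}|$ or $|M_{21}M_{42}|$, so it is bounded below. Every other nonzero minor satisfies
$$N(I,J)\geqslant N(I_0,J_0)+\min\{s,t\}.$$
To see this, first suppose $1\in J$. The minor vanishes for $I=\{3,\dots,d\}$. Among the remaining $I$, the set $I_0$ uniquely maximizes $\nu$, and $J_0$ uniquely minimizes $\nu$. In both cases the margin is at least $1$, which gives the inequality. Now suppose $1\notin J$. Then $\nu(J)\geqslant\nu(J_0)+L$ and $\nu(I)\leqslant\nu(I_0)+1$, so the difference is at least $Ls-t\geqslant s$.

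Since $\min\{s,t\}\geqslant(s+t)/L$, the $(I_0,J_0)$ minor dominates all the others by the required factor. The columns of $B(z_2,v)$ indexed by $I_0$ span a plane $O(\varepsilon)$-close to $\Pi(j,j')$. The columns of $B(z_1,u)$ not indexed by $J_0$ span $V^2(u^{-1}z_-)$, which is $O(\varepsilon)$-close to $V^2(a_i^{-1})$. This proves \eqref{type}.

\smallskip
\emph{Step 4: the eigenvalue gap.} Let $\gamma$ be a cyclically reduced primitive word. Extend each occurrence of $a_2^{-1}a_1$ in $\gamma^\infty$ to a maximal subword $v^{-1}u$, with $u$ a prefix of $z_1$ and $v$ a prefix of $z_2$. When $d=4$, likewise extend each occurrence of $a_1^{-1}a_2$ to a maximal subword $u^{-1}v$. None of these subwords contains a positive letter followed by a negative one. So they are finite and pairwise disjoint. Call them, together with each of the remaining letters, \emph{syllables}.

By Lemma \ref{rigid}, applied to $\gamma$ and to $\gamma^{-1}$, we have $|u|\leqslant C_0|v|$ and $|v|\leqslant C_0|u|$ in each long syllable. By Step 3, every syllable therefore has a type $(Q,Q')$. If its first letter is $y$, then $Q=V^k(y)$, except that $Q=\Pi(j,j')$ for $v^{-1}u$. If its last letter is $x$, then $Q'=V^2(x^{-1})$, except that $Q'=\Pi(j,j')$ for $u^{-1}v$.

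Consider two consecutive syllables, meeting in the letters $xy$. We check that the plane $Q'$ of the first is transverse to the plane $Q$ of the second.
\begin{itemize}
\item If neither is a plane $\Pi$, this follows from (G2). The excluded pairs correspond to words $xy$ that occur only inside syllables.
\item If only $Q=\Pi(j,j')$ is, then $x^{-1}\neq a_j^{-1}$ because $\gamma^\infty$ is reduced, and $x^{-1}\neq a_{j'}$ by maximality. So (G4) applies. The case where only $Q'$ is a plane $\Pi$ is symmetric.
\item If $Q'=\Pi(j,j')$ and $Q=\Pi(l,l')$, then $xy=a_ja_l^{-1}$. So $j\neq l$, and (G4) applies.
\end{itemize}
Only finitely many planes are involved. For small $\varepsilon$, the syllables thus satisfy the hypotheses of Lemma \ref{AP}, with $\eta$ independent of $\varepsilon$ and $\gamma$. Conjugate $\gamma$ so that it is a product of syllables. Then
$$e^{-(\mu_k-\mu_{k+1})(\rho(\gamma^m))}\leqslant(C'\varepsilon^{1/L})^{m\Vert\gamma\Vert}$$
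for all $m\geqslant1$, where $C'$ is a uniform constant. Choose $\varepsilon$ so small that $C'\varepsilon^{1/L}\leqslant e^{-1}$. Letting $m\to\infty$ gives $(\lambda_k-\lambda_{k+1})(\rho(\gamma))\geqslant\Vert\gamma\Vert$ for every primitive $\gamma$.
\end{proof}

\subsection{The remaining dimensions}

\begin{proof}[Proof of Theorem \ref{MT1} (b)]
We use two operations.

If $(d,1)$ is exceptional, then so is $(d+1,1)$. Indeed, rescale an example $\rho$ so that $|\det\rho|=1$. Then $\lambda_1\geqslant(\lambda_1-\lambda_2)/2$, so the first eigenvalue gap of $\rho\oplus\mathbf1$ lies between one half of the gap of $\rho$ and the whole of it. The same holds for singular values.

If $(d,k)$ is exceptional, then so is $(d+2,k+1)$. Indeed, given an example $\rho$, take a Schottky representation $\tau:F_n\to\mathrm{SL}(2,\R)$ with $\mu_1(\tau(g))\geqslant\max_j|\mu_j(\rho(g))|$ for all $g$. It exists by Lemma \ref{AP}, using generators with distinct fixed points and large eigenvalues. The gaps of $\rho\oplus\tau$ at index $k+1$ are those of $\rho$ at index $k$, for both singular values and eigenvalues.

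By symmetry, we may assume $2k\leqslant d$. For $n\geqslant3$, we use Proposition \ref{tangency}. The pair $(3,1)$ yields all $d\geqslant2k+1$, and $(4,2)$ yields all $d=2k\geqslant4$. These are all the cases with $d\geqslant3$. For $n=2$, we use Example \ref{dihedral}. The pair $(4,1)$ yields all $d\geqslant2k+2$, the pair $(4,2)$ yields all $d=2k\geqslant4$, and $(5,2)$ yields all $d=2k+1\geqslant5$. These are all the cases with $d\geqslant4$.
\end{proof}

\end{document}
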